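# The Price of Strategyproofness in Random Assignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** No random assignment mechanism is strategyproof, fair and efficient. We show that exact strategyproofness and fairness cost each agent only a constant factor, relative to two standard efficient solutions.

With ordinal reports, we construct a strategyproof mechanism that gives every agent a $q/(q+2+e)$ fraction of her probabilistic serial lottery, in the sense of stochastic dominance. Here $q$ is the smallest capacity. The bound does not depend on the numbers of agents and objects, and a loss of order $1/q$ is unavoidable. Random serial dictatorship has no such guarantee for any $q$.

With cardinal reports, we construct a strategyproof mechanism that gives every agent a $1/(4e+o(1))$ fraction of her Nash bargaining utility. This answers an open question of Abebe, Cole, Gkatzelis and Hartline.

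Both mechanisms are anonymous, assign an object to everyone, and leave no agent worse off than under equal division.

## 1. Introduction

Zhou [16] proved that no mechanism for assigning indivisible objects without money is strategyproof, symmetric and ex ante efficient. Bogomolnaia and Moulin [3] proved the ordinal analogue. Their probabilistic serial mechanism (PS) is ordinally efficient and envy-free, but manipulable.

One response is to weaken the incentive requirement. Mennle and Seuken [12] show that PS is *partially strategyproof*: truth-telling is dominant for agents whose values for different objects are far enough apart. We keep full strategyproofness instead, and ask how much each agent must give up.

### Model

There is a set $N$ of $n\ge2$ agents and a finite set $M$ of objects. Object $a$ has integer capacity $q_a\ge1$. Write
$$\mathbf q=(q_a)_{a\in M},\qquad q=\min_a q_a,\qquad Q=\sum_a q_a\ge n .$$
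An *assignment* gives each agent a lottery $x_i$ over $M$, with $\sum_i x_i\le\mathbf q$. By the Birkhoff–von Neumann theorem, it can be realized as a lottery over deterministic assignments. *Equal division* is the lottery $\omega=\mathbf q/Q$. We write $x_i(U)=\sum_{a\in U}x_{ia}$, and $S-i$, $S+i$ for $S\setminus\{i\}$, $S\cup\{i\}$.

In an **ordinal** mechanism, agents report strict rankings. A *top set* of an agent is a nonempty initial segment of her ranking. The mechanism is *strategyproof* if, whatever the others report, truth-telling maximizes $x_i(U)$ for every top set $U$ of $i$. It is *proportional* if always $x_i(U)\ge\omega(U)$ for these sets.

In a **cardinal** mechanism, agents report values $v_i\in\mathbb R_{\ge0}^M$. The mechanism is *strategyproof* if truth-telling always maximizes $v_i\cdot x_i$. It is *proportional* if always $v_i\cdot x_i\ge v_i\cdot\omega$.

A mechanism is *anonymous* if renaming the agents renames their lotteries accordingly.

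### Previous results

**Ordinal reports.** For a fixed set of objects and growing capacities, random serial dictatorship (RSD) and PS become equivalent (Che and Kojima [4]). Hashimoto [8] gives other strategyproof approximations in large markets. With many object types, RSD is typically ordinally inefficient (Manea [11]).

Other results weaken incentives. PS is truthful for a given utility function once capacities are large enough (Kojima and Manea [10]). Manipulating PS raises utility by a factor of at most $3/2$ (Wang, Wei and Zhang [15]). Mixtures of RSD and PS trade efficiency against partial strategyproofness [13]. We know of no earlier strategyproof mechanism that approximates PS for every agent within a factor independent of the size of the market.

**Cardinal reports.** Take $n$ objects of unit capacity. The *Nash bargaining solution* $x^*$ maximizes $\prod_i v_i\cdot(x_i-\omega)$ over assignments in which every factor is nonnegative. Agents indifferent among all objects are omitted from the product.

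Abebe, Cole, Gkatzelis and Hartline [1] gave a strategyproof mechanism that approximates every agent's utility in $x^*$ within a factor $O(2^{2\sqrt{\log n}})$. Their bound is $4e\rho$, where $\rho$ measures the failure of population monotonicity, and they showed that $\rho$ can be $\Omega(2^{\sqrt{\log n}/2})$. They asked whether a constant factor is possible.

### New results

Say that an ordinal mechanism *$\beta$-approximates PS* if $x_i(U)\ge \mathrm{PS}_i(U)/\beta$ at every profile, for every agent $i$ and every top set $U$ of $i$. Every agent then obtains at least $1/\beta$ of her PS utility, for every nonnegative utility function consistent with her ranking.

**Theorem 1.**

**(a)** Every market has a strategyproof, anonymous and proportional ordinal mechanism that $\beta$-approximates PS with
$$\beta=1+\frac{2+e}{q}.$$
It is also nearly envy-free: $x_j(U)-x_i(U)<7/q$ for all agents $i,j$ and every top set $U$ of $i$.

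**(b)** For every $q$, there is a market with all capacities equal to $q$ in which every strategyproof $\beta$-approximation of PS has
$$\beta\ge1+\frac1{16q+8}.$$

**(c)** For every $q$ and $\beta$, there is a market with smallest capacity $q$ in which RSD does not $\beta$-approximate PS.

The worst-case price of strategyproofness relative to PS is therefore $1+\Theta(1/q)$, however many objects there are. With unit capacities it is below $6$.

Garg, Tao and Végh [7] proved that, with unit capacities, PS approximates the maximum Nash welfare within a factor $\ln n+1$. By Theorem 1, a strategyproof ordinal mechanism does so within $(3+e)(\ln n+1)$.

**Theorem 2.** Consider $n$ agents and $n$ objects of unit capacity.

**(a)** There is a strategyproof, anonymous and proportional cardinal mechanism such that, at every profile and for every agent,
$$v_i\cdot x_i\ \ge\ \frac{v_i\cdot x_i^*}{\beta_n},\qquad \beta_n\le\min\{n,\ 4e+o(1)\}.$$
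The $o(1)$ term depends only on $n$. In particular, $\beta_n$ is bounded by an absolute constant.

**(b)** Every strategyproof mechanism with such a guarantee has $\beta_n\ge 13/12-o(1)$.

Since $x^*$ is Pareto efficient, no assignment gives every agent more than $\beta_n$ times her utility under this mechanism. Thus Zhou's three requirements become compatible when efficiency is relaxed by a constant factor.

### Method

Suppose $Q=n$, and start from equal division. For each pair of agents, use the reports of the *other* $n-2$ agents to build a menu. Each member of the pair receives her own favorite element of the menu and hands over her partner's favorite:
$$x_i=\omega+\kappa\sum_{k\ne i}\Big(i\text{'s favorite from menu }\{i,k\}-k\text{'s favorite from menu }\{i,k\}\Big).$$

For any menus and any $\kappa>0$, this rule is strategyproof, balanced and proportional. The difficulty is to keep the probabilities nonnegative when $\kappa$ has order $1/n$ and the menus are generous enough to match the benchmark.

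For Theorem 1, the menus come from running PS with capacities increased by exponential noise. A change of variables shows that the agents' choices overuse each object by only an additive constant. For Theorem 2, the menus come from the partial allocation mechanism of Cole, Gkatzelis and Goel [5], which is also used in [1]. We leave out one agent at a time, whereas [1] leaves out half of them. This removes the factor $\rho$.

Pairwise exchanges from equal division were studied by Shende and Purohit [14]. Our use of exponential noise draws on the stability arguments of perturbed-leader algorithms [9] and differential privacy [6]. The proofs below are self-contained.

## 2. Proof of Theorem 1

### 2.1 Eating processes

Fix a profile. Let $S\subseteq N$, and let $c\in(0,\infty]^M$ be a supply vector with $\sum_a c_a\ge|S|$. In the *process* $(S,c)$, each agent of $S$ eats her favorite open object at unit speed during the time interval $[0,1)$. An object closes when its supply has been eaten.

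Let $t_a(S,c)$ be the closing time of $a$, set to $1$ if $a$ does not close earlier. Let $C_a^{S,c}(\tau)$ be the amount of $a$ eaten by time $\tau$.

For any agent $j$, whether or not she belongs to $S$, define a lottery $d_j(S,c)$. Its $a$-coordinate is the length of time during which $a$ is her favorite open object:
$$d_{ja}(S,c)=\Big(t_a(S,c)-\max_{b\succ_j a}t_b(S,c)\Big)^+ .$$
The empty maximum is $0$. For $j\notin S$, think of $j$ as a *shadow* who eats without depleting anything. By definition, $\mathrm{PS}_i=d_i(N,\mathbf q)$.

For every nonempty $U\subseteq M$,
$$d_j(S,c)(U)\le\max_{a\in U}t_a(S,c),\quad\text{with equality if }U\text{ is a top set of }j. \tag{1}$$

The following monotonicity property is standard.

**Lemma 3.** Let $S\subseteq S'$ and $c\ge c'$.

1. $t_a(S',c')\le t_a(S,c)$ for all $a$.
2. $0\le C_a^{S',c}(\tau)-C_a^{S,c}(\tau)\le|S'\setminus S|\,\tau$ for all $a$ and $\tau$.

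*Proof.* Write $t=t(S,c)$ and $t'=t(S',c')$. If the first claim fails, choose $a$ with $t_a<t'_a$ and $t_a$ minimal. At any time $\tau<t_a$, every object closed in $(S,c)$ is also closed in $(S',c')$, and $a$ is open in both. So every agent eating $a$ in the first process is eating it in the second. Since $t_a<1$, we get $C_a^{S',c'}(t_a)\ge c_a\ge c'_a$. This contradicts $t_a<t'_a$.

Now take $c'=c$. By the first claim, the same comparison shows that $C_a^{S',c}\ge C_a^{S,c}$ up to time $t'_a$. After that time, $C_a^{S',c}=c_a$. So the differences in the second claim are nonnegative. Their sum over $a$ is $|S'\setminus S|\tau$. ∎

### 2.2 Random supplies

From now on, let
$$c_a=q_a+\xi_a,$$
where the $\xi_a$ are independent exponential random variables with mean $1$. Thus $c$ has density $\varphi(c)=\exp(-\sum_a(c_a-q_a))$ on $\Omega=\{c:c_a>q_a\text{ for all }a\}$.

The next lemma turns a shadow into a real eater, at a bounded cost in probability.

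**Lemma 4.** Let $k\notin S$, and define $F:\Omega\to\Omega$ by $F(c)=c+d_k(S,c)$. Then
$$t(S+k,F(c))=t(S,c). \tag{2}$$
Moreover, for every measurable $H\ge0$,
$$\mathbb E\,H(F(c))\le e\;\mathbb E\,H(c). \tag{3}$$

*Proof.* Let all agents of $S+k$ eat according to the closing times $t=t(S,c)$. Before time $t_a$, the agents of $S$ have eaten less than $c_a$ of $a$, and $k$ has eaten at most $d_{ka}(S,c)$. If $t_a<1$, they have together eaten exactly $F(c)_a$ at time $t_a$. This trajectory is therefore the process $(S+k,F(c))$, which proves (2).

In particular, $F$ is injective, because $c=F(c)-d_k(S+k,F(c))$.

We next show that $F$ does not decrease volume. For a list $\sigma=(a_1,\dots,a_r)$ of distinct objects, let $\Omega_\sigma$ be the set of $c\in\Omega$ for which
$$t_{a_1}<\dots<t_{a_r}<1\quad\text{and}\quad t_b=1\text{ for all other }b .$$
These finitely many sets cover $\Omega$ up to a null set. Indeed, the supplies of the objects closing before time $1$ are a piecewise linear function of their closing times. A tie between two such times confines those supplies to a set of lower dimension.

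On $\Omega_\sigma$, each $d_j(S,c)$ is a fixed affine function of $t_{a_1},\dots,t_{a_r}$. Its $a_\ell$-coordinate involves only $t_{a_1},\dots,t_{a_\ell}$. The coefficient of $t_{a_\ell}$ there is $1$ if $j$ eats $a_\ell$, and $0$ otherwise. The equations
$$c_{a_\ell}=\sum_{j\in S}d_{ja_\ell}(S,c),\qquad \ell=1,\dots,r,$$
thus form a triangular system. Its $\ell$-th diagonal entry is the number $n_\ell\ge1$ of agents of $S$ who eat $a_\ell$. Hence $t_{a_\ell}$ is a linear function of $c_{a_1},\dots,c_{a_\ell}$, with coefficient $1/n_\ell$ on $c_{a_\ell}$.

Order the coordinates as $a_1,\dots,a_r$, followed by the remaining objects. On $\Omega_\sigma$, the map $F$ is then affine with a triangular matrix, and each diagonal entry is $1$ or $1+1/n_\ell$. Its determinant is at least $1$.

Finally, $d_k(S,c)$ has total mass $1$, so $\varphi(c)=e\,\varphi(F(c))$. Changing variables on each $\Omega_\sigma$ and using injectivity gives
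$$\int_\Omega H(F(c))\varphi(c)\,dc=e\int_\Omega H(F(c))\varphi(F(c))\,dc\le e\int_\Omega H(c')\varphi(c')\,dc'. \qquad∎$$

Write $\bar d_j(S)=\mathbb E\,d_j(S,c)$. The main estimate concerns a group in which each member is a shadow in the process run by the others.

**Lemma 5.** For every $R\subseteq N$ and every object $a$,
$$\sum_{k\in R}\bar d_{ka}(R-k)\le q_a+1+e .$$

*Proof.* Consider a time $\tau$ at which shadow $k$ eats $a$ in the process $(R-k,c)$. Call $\tau$ *early* for $k$ if $C_a^{R-k,c}(\tau)<q_a$, and *late* otherwise.

*Early times.* Fix $c$, and let $c^\infty$ be $c$ with the supply of $a$ made infinite. Let $\tau$ be early for $k$. The processes $(R-k,c)$ and $(R-k,c^\infty)$ agree up to time $\tau$, since $a$ is still open.

By Lemma 3(1), every object that $k$ prefers to $a$ is closed at time $\tau$ in $(R,c^\infty)$. So $k$ eats $a$ at time $\tau$ in that process. By Lemma 3(2),
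$$C_a^{R,c^\infty}(\tau)\le C_a^{R-k,c^\infty}(\tau)+\tau<q_a+1 .$$
Thus all early consumption, by all $k\in R$, is part of the first $q_a+1$ units of $a$ eaten in the single process $(R,c^\infty)$. Its total is at most $q_a+1$.

*Late times.* Let $H_k(c)$ be the amount of $a$ that $k$ eats in $(R,c)$ at times when $C_a^{R,c}\ge q_a$. Then
$$\sum_{k\in R}H_k(c)\le c_a-q_a .$$
Let $F_k$ be the map of Lemma 4 for $S=R-k$. By (2), at each of her late times, $k$ eats $a$ in $(R,F_k(c))$, and the others have already eaten at least $q_a$ of it. Her late consumption is therefore at most $H_k(F_k(c))$. By (3), the expected total late consumption is at most
$$\sum_{k\in R}\mathbb E\,H_k(F_k(c))\le e\sum_{k\in R}\mathbb E\,H_k(c)\le e\,\mathbb E\,\xi_a=e. \qquad∎$$

### 2.3 The mechanism: proof of part (a)

Define the lotteries
$$A_i=\frac1{n-1}\sum_{k\ne i}\bar d_i(N-i-k),\qquad B_i=\frac1{n-1}\sum_{k\ne i}\bar d_k(N-i-k),$$
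and the constants
$$\gamma=\frac q{q+2+e},\qquad \lambda=\frac{1-\gamma}{Q/n-\gamma}\in(0,1].$$
The mechanism is
$$x_i=\gamma A_i+\lambda\Big(\frac{\mathbf q}n-\gamma B_i\Big). \tag{4}$$
When $Q=n$, this reads $x_i=\omega+\gamma(A_i-B_i)$. The mechanism is clearly anonymous.

**Feasibility.** Lemma 5 with $R=N-i$ gives $(n-1)B_{ia}\le q_a+1+e$. Also $B_{ia}\le1$. Hence
$$nB_{ia}\le q_a+2+e\le q_a/\gamma ,$$
so the second term of (4) is nonnegative. That term has mass $\lambda(Q/n-\gamma)=1-\gamma$, so $x_i$ is a lottery.

Exchanging $i$ and $k$ shows that $\sum_iA_i=\sum_iB_i$. Put $Y=\gamma\sum_iB_i$, so that $Y\le\mathbf q$. Then
$$\sum_i x_i=Y+\lambda(\mathbf q-Y)\le\mathbf q .$$

**Strategyproofness.** Neither $B_i$ nor the closing times $t(N-i-k,c)$ depend on $i$'s report. By (1), truth-telling maximizes $A_i(U)$ for every true top set $U$.

**Approximation.** Let $U$ be a top set of $i$. Lemma 3(1) gives $t(N-i-k,c)\ge t(N,\mathbf q)$. By (1), $A_i(U)\ge\mathrm{PS}_i(U)$. Therefore $x_i(U)\ge\gamma\,\mathrm{PS}_i(U)$.

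**Proportionality.** By (1), $A_i(U)\ge B_i(U)$. Under PS, either some object of $U$ stays open until time $1$, or eating all of $U$ takes time at least $\mathbf q(U)/n$. Hence $A_i(U)\ge\mathrm{PS}_i(U)\ge\omega(U)$. It follows that
$$x_i(U)\ge\gamma(1-\lambda)A_i(U)+\lambda\frac{\mathbf q(U)}n\ge\Big(\gamma(1-\lambda)+\lambda\frac Qn\Big)\omega(U)=\omega(U).$$

**Envy.** Fix $c$, an object $a$, and distinct agents $j,k$. Put $t=t_a(N,c)$ and $t'=t_a(N-j-k,c)\ge t$. We claim that $t'\le t+2/q$.

This is clear if $t=1$, so assume $t<1$. The function $C=C_a^{N-j-k,c}$ is convex on $[0,t']$, because no agent leaves an open object. It satisfies $C(0)=0$ and $C(t')\le c_a$. Lemma 3(2) gives $C(t)\ge c_a-2t$. Hence
$$\frac{c_a}{t'}\ge\frac{C(t')}{t'}\ge\frac{C(t)}t\ge\frac{c_a}t-2 .$$
So $t'-t\le2tt'/c_a\le2/q$, as claimed.

For a top set $U$ of $i$, let $h=\mathbb E\max_{a\in U}t_a(N,c)$. Then $x_i(U)\ge\gamma h$, while $x_j(U)\le\gamma(h+2/q)+1-\gamma$. Therefore
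$$x_j(U)-x_i(U)\le\frac{4+e}{q+2+e}<\frac7q. \qquad∎$$

### 2.4 The lower bound: proof of part (b)

We replicate the motivating example of [12]. There are three objects $a,b,z$, each of capacity $q$. There are $q$ agents of each of the types
$$\text{I}:\ a\succ b\succ z,\qquad \text{II}:\ b\succ a\succ z,\qquad \text{III}:\ b\succ z\succ a .$$
Under PS, $b$ closes at time $1/2$ and $a$ at time $3/4$. A $\beta$-approximation must therefore give each type II agent probability at least $3/(4\beta)$ of $\{a,b\}$. It must give each type III agent probability at least $1/(2\beta)$ of $b$.

Suppose one type I agent reports type II. Then $b$ closes at time $s=q/(2q+1)$. Object $a$ closes at the time $t$ satisfying $2qt+qs=2q$, which is
$$t=\frac34+\frac1{8q+4}.$$
The mechanism must give this agent probability at least $t/\beta$ of $\{a,b\}$. That set is also a top set of her true ranking. By strategyproofness, every type I agent receives at least $t/\beta$ of $\{a,b\}$ at the original profile.

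Adding up the use of $a$ and $b$ at the original profile gives
$$\frac q\beta\Big(t+\frac34+\frac12\Big)\le2q .$$
Hence $\beta\ge1+1/(16q+8)$. ∎

### 2.5 Random serial dictatorship: proof of part (c)

Take objects $a,b_1,\dots,b_L$ of capacity $q$, and one further object of capacity $Lq$. Agent $0$ ranks $a$ first. For each $\ell$, a group of $2q$ agents ranks $b_\ell$ first and $a$ second. Under PS, agent $0$ eats $a$ alone until time $1/2$, so $\mathrm{PS}_{0a}\ge1/2$.

Generate the RSD order from independent uniform arrival times in $[0,1]$. Condition on agent $0$ arriving at time $s>0$. Independently, each group has at least $q+1$ earlier arrivals with probability at least $s^{q+1}$. While $a$ is available, every such group takes a copy of it. So if there are at least $q$ such groups, agent $0$ does not get $a$.

For each $s>0$, this event has probability tending to $1$ as $L\to\infty$. By dominated convergence, $\mathrm{RSD}_{0a}\to0$. ∎

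## 3. Proof of Theorem 2

Now $|M|=n$ and all capacities are $1$, so $\omega$ is uniform. Agent $j$'s *gain* from a lottery $y$ is
$$g_j(y)=v_j\cdot(y-\omega).$$
Call $j$ *indifferent* if $v_j$ is constant, so that $g_j\equiv0$.

An *$S$-allocation* is a family of lotteries $y=(y_j)_{j\in S}$ with $\sum_{j\in S}y_j=|S|\,\omega$. For $T\subseteq S$, let $\Pi_T(y)$ be the product of $g_j(y_j)$ over the non-indifferent agents $j\in T$. The empty product is $1$.

### 3.1 The mechanism

**Menus.** Let $T$ be a set of $n-2$ agents, and add a nameless newcomer $0$. Let $\mathcal Y(T)$ be the set of $(T+0)$-allocations in which all agents of $T$ have nonnegative gain. Define
$$\Psi(T)=\max_{y\in\mathcal Y(T)}\Pi_T(y),\qquad f_T(y)=\frac{\Pi_T(y)}{\Psi(T)}\in[0,1].$$
Here $\Psi(T)>0$, because every non-indifferent agent of $T$ can make a small improving trade with the newcomer. The menu is the set of net trades
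$$K(T)=\{f_T(y)\,(y_0-\omega):y\in\mathcal Y(T)\}.$$
It depends only on the reports of $T$.

**Choices.** For each $k$, let $y^k$ maximize $\Pi_{N-k}$ over the $(N-k)$-allocations with nonnegative gains. The maximizers form a compact convex set, and we take the one of least Euclidean norm. For $i\ne k$, put
$$z_i^k=f_{N-i-k}(y^k)\,(y_i^k-\omega),$$
with $i$ in the role of the newcomer. Then $z_i^k\in K(N-i-k)$, and
$$v_i\cdot z_i^k=\max_{z\in K(N-i-k)}v_i\cdot z\ \ge0. \tag{5}$$

To see (5), let $T=N-i-k$. The value to $i$ of the menu element given by $y$ is $\Pi_T(y)g_i(y_i)/\Psi(T)$. This vanishes if $i$ is indifferent. Otherwise it equals $\Pi_{N-k}(y)/\Psi(T)$ when $g_i(y_i)\ge0$, and is nonpositive when $g_i(y_i)<0$. So $y^k$ maximizes it.

**Outcome.** The mechanism is
$$x_i=\omega+\frac1{2(n-1)}\sum_{k\ne i}\big(z_i^k-z_k^i\big). \tag{6}$$
It is anonymous, and it is unchanged if any $v_j$ is multiplied by a positive constant.

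**Feasibility.** Every $z_i^k$ has coordinate sum $0$, so each $x_i$ has mass $1$. The trades cancel in pairs, so $\sum_ix_i=n\omega$. Coordinatewise,
$$z_i^k\ge-\omega,\qquad \sum_{k\ne i}z_k^i\le\sum_{k\ne i}y_k^i=(n-1)\omega. \tag{7}$$
Hence $x_i\ge\omega-\omega/2-\omega/2=0$.

**Strategyproofness.** Neither $z_k^i$ nor $K(N-i-k)$ depends on $i$'s report. By (5), truth-telling gives $i$ a best element of each menu.

**Proportionality.** Both $z_i^k$ and $z_k^i$ belong to $K(N-i-k)$. By (5), $v_i\cdot(z_i^k-z_k^i)\ge0$ for every $k$.

Since $v_i\cdot x_i^*\le n\,v_i\cdot\omega$, proportionality already gives $\beta_n\le n$.

### 3.2 The factor $4e+o(1)$

Fix a profile and an agent $i$. All $o(1)$ terms below are bounded in absolute value by functions of $n$ alone.

The plan is to show that, for most $k$, the menu $K(N-i-k)$ contains an element worth a constant fraction of $i$'s gain in $x^*$.

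**Step 1: normalization.** By proportionality, we may assume $g_i(x_i^*)>0$.

For each non-indifferent $j$, some $g_\ell$ is not a positive multiple of $g_j$. Otherwise the numbers $g_j(x_\ell^*)$ would be nonnegative with sum $0$, forcing all gains to vanish. So $j$ has a small trade with $\ell$, starting from $\omega$, that benefits $j$ and does not hurt $\ell$. Adding these trades shows that $\Pi_N(x^*)>0$.

We may therefore rescale so that $g_j(x_j^*)=1$ for every non-indifferent $j$. Put $\theta=v_i\cdot\omega$, so that $v_i\cdot x_i^*=1+\theta$. If $\theta>1/2$, proportionality gives a factor $3$. Assume from now on that $\theta\le1/2$.

**Step 2: prices.** The first-order condition for maximizing $\log\Pi_N$ says that $x^*$ maximizes $\sum_jv_j\cdot y_j$ over all assignments $y$. By linear programming duality, there is $p\in\mathbb R^M$ such that each $x_j^*$ maximizes $(v_j-p)\cdot y$ over all lotteries $y$. Define the *regret*
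$$R_j(y)=(v_j-p)\cdot(x_j^*-y)\ge0,$$
and put
$$r_{jk}=R_j(x_k^*),\qquad r_j=R_j(\omega)=\frac1n\sum_kr_{jk}.$$
Since $\sum_j(x_j^*-\omega)=0$,
$$\sum_jr_j=\sum_jg_j(x_j^*)\le n. \tag{8}$$
We also have
$$\pi_j:=p\cdot(x_j^*-\omega)=g_j(x_j^*)-r_j\in[-r_j,\,1]. \tag{9}$$

**Step 3: good partners.** Let $D=n^{1/3}$ and $G=\{j\ne i:r_j\le D\}$. Call $k$ *good* if $k\in G$ and at most $n/\sqrt D$ agents $j$ have $r_{jk}>D$.

By (8), at most $n/D$ agents have $r_j>D$, and at most $n^2/D$ pairs have $r_{jk}>D$. So all but $o(n)$ agents are good.

For good $k$, put
$$J=\{j\in G-k:r_{jk}\le D\},\qquad \delta=\frac1{|J|+1}=\frac{1+o(1)}n .$$
For $j\ne k$, define
$$\hat y_j=\begin{cases}(1-\delta)x_j^*+\delta x_k^*,&j\in J,\\[2pt](1-\delta)x_j^*+\delta\omega,&j\notin J.\end{cases}$$
This is an $(N-k)$-allocation, because $\delta|J|=1-\delta$ and
$$\sum_{j\ne k}(\hat y_j-\omega)=-(1-\delta)(x_k^*-\omega)+\delta|J|\,(x_k^*-\omega)=0 .$$

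For non-indifferent $j\ne k$, write $g_j(\hat y_j)=1+\eta_j$. If $j\notin J$, then $\eta_j=-\delta$. If $j\in J$, then $\eta_j=\delta(\pi_k-\pi_j-r_{jk})$. By (9),
$$|\eta_j|\le\delta(2D+1)=o(1),\qquad \sum_j\eta_j^2=O(D^2/n)=o(1). \tag{10}$$
In particular, these gains are all positive when $n$ is large.

Let $L_k=\sum_{j\ne k}R_j(\hat y_j)$. Since $R_j$ is affine and vanishes at $x_j^*$,
$$L_k=\delta\Big(\sum_{j\in J}r_{jk}+\sum_{j\notin J,\ j\ne k}r_j\Big)\le\delta\Big(\sum_{j\in G}r_{jk}+\sum_{j\notin G}r_j\Big).$$
The inequality holds because $r_j\le D<r_{jk}$ for $j\in(G-k)\setminus J$. The last bracket is nonnegative for every $k\in N$, and its average over $N$ is $\sum_jr_j\le n$. Hence
$$\text{the average of }L_k\text{ over good }k\text{ is at most }1+o(1). \tag{11}$$

**Step 4: a valuable menu element.** Fix a good $k$ and let $T=N-i-k$. Let $\tilde y\in\mathcal Y(T)$ attain $\Psi(T)$, with $i$ as the newcomer. Both $\tilde y$ and $\hat y$ are $(N-k)$-allocations, so their total prices agree. Therefore
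$$\sum_{j\ne k}v_j\cdot(\tilde y_j-\hat y_j)=\sum_{j\ne k}\big(R_j(\hat y_j)-R_j(\tilde y_j)\big)\le L_k .$$
Since $v_i\cdot\tilde y_i\ge0$ and $v_i\cdot\hat y_i=1-\delta+\theta$, removing the term $j=i$ gives
$$\sum_{j\in T}\big(g_j(\tilde y_j)-g_j(\hat y_j)\big)\le L_k+1+\theta .$$

Now use $\log s\le s-1$, together with $\log(1+\eta)\ge\eta-\eta^2$ for $|\eta|\le1/2$. By (10),
$$\log\frac{\Psi(T)}{\Pi_T(\hat y)}\le L_k+1+\theta+o(1).$$

Consider the midpoint $y=(\hat y+\tilde y)/2\in\mathcal Y(T)$. Applying the AM–GM inequality to each factor,
$$f_T(y)\ge\sqrt{\frac{\Pi_T(\hat y)}{\Psi(T)}}\ge\exp\Big(-\frac{L_k+1+\theta}2-o(1)\Big).$$
Also $g_i(\hat y_i)=1-\delta$ and $g_i(\tilde y_i)\ge-\theta$, so $g_i(y_i)\ge(1-\delta-\theta)/2$. By (5) and $\theta\le1/2$,
$$v_i\cdot z_i^k\ \ge\ f_T(y)\,g_i(y_i)\ \ge\ (1-o(1))\,\frac{1-\theta}2\,\exp\Big(-\frac{L_k+1+\theta}2\Big).$$

**Step 5: averaging.** Partners who are not good contribute nonnegative amounts, by (5). Jensen's inequality and (11) give
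$$\frac1{n-1}\sum_{k\ne i}v_i\cdot z_i^k\ge(1-o(1))\,\frac{(1-\theta)e^{-\theta/2}}{2e}.$$
By (7) and $v_i\ge0$, the terms subtracted in (6) cost $i$ at most $\theta/2$. Also $(1-\theta)e^{-\theta/2}\ge1-3\theta/2$. Therefore
$$v_i\cdot x_i\ge(1-o(1))\Big(\frac\theta2+\frac{1-3\theta/2}{4e}\Big)\ge(1-o(1))\,\frac{1+\theta}{4e}.$$
Since $v_i\cdot x_i^*=1+\theta$, part (a) follows. ∎

### 3.3 The lower bound: proof of part (b)

Fix two objects $a,b$. Agent $1$ values $a$ at $1$ and $b$ at $w$. Agent $2$ values $a$ at $1$. Each other agent values a different one of the remaining objects at $1$. All other values are $0$.

In the Nash bargaining solution, the other agents get their own objects. Agent $1$ gets $a$ with some probability $s$ and $b$ otherwise. As $n\to\infty$, $s$ converges to the unique maximizer of $(w+(1-w)s)(1-s)$ on $[0,1]$. The utilities of agents $1$ and $2$ therefore converge to
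$$(1/2,\ 1)\ \text{ if }w=1/2,\qquad (1/2,\ 2/3)\ \text{ if }w=1/4 .$$

Suppose a strategyproof mechanism guarantees a fraction $\alpha$ of these utilities. We suppress additive $o(1)$ terms.

When $w=1/4$, the guarantees give $x_{1a}\le1-2\alpha/3$ and $x_{1a}+x_{1b}/4\ge\alpha/2$. Hence
$$x_{1a}+x_{1b}/2\ge\alpha-x_{1a}\ge5\alpha/3-1 .$$
When $w=1/2$, agent $2$'s guarantee gives $x_{1a}\le1-\alpha$. Hence
$$x_{1a}+x_{1b}/2\le(1+x_{1a})/2\le1-\alpha/2 .$$
An agent with $w=1/2$ must not gain by reporting $w=1/4$. So $5\alpha/3-1\le1-\alpha/2$, which gives $\alpha\le12/13+o(1)$. ∎

## 4. What remains open

Theorem 1 determines the order of the loss in $q$, but the constants in the two theorems are not matched by the lower bounds.

The mechanisms are not ex post efficient in general, and we do not know whether that property can be added. Exact envy-freeness is a more severe requirement: together with strategyproofness, it already rules out unanimity for ordinal mechanisms [2].

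Finally, mechanism (6) is specified by $O(n^2)$ convex programs, while mechanism (4) is specified by expectations over the supplies. We make no claim that either can be evaluated exactly in polynomial time.
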